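\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}{Claim}
\newtheorem*{Conjecture*}{Conjecture}
\newtheorem{Conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator{\dl}{dl}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Fixed-point-free automorphisms of composite order]{Finite groups with a fixed-point-free automorphism of composite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is an old problem whether the derived length of a finite group with a fixed-point-free automorphism of order $n$ is bounded in terms of $n$. The answer was known for $n$ prime and for $n=4$. We show that for every $n$ the answer is positive once finitely many primes, none of them congruent to $1$ modulo $n$, are excluded from the order of the group. We also settle the case $n=6$, with no restriction on the primes. The proofs combine the eigenvalues of the automorphism on abelian sections with Lie methods applied to suitable subgroups.
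\end{abstract}

\maketitle

\section{Introduction}

An automorphism $\varphi$ of a group $G$ is {\bf fixed-point-free} if $C_G(\varphi)=1$. Few finite groups have such an automorphism of a given order $n$. For instance, if $n=2$ then $G$ is abelian. For any $n$, the group $G$ is solvable \cite{Ro} and its Fitting height is bounded in terms of $n$ \cite{Da}. This paper is about the derived length $\dl(G)$.

If $n$ is prime, then $G$ is nilpotent by a theorem of J.~G.~Thompson \cite{Th}, and its class is bounded in terms of $n$ by a theorem of G.~Higman \cite{Hi}. L.~G.~Kov\'acs \cite{Ko} bounded the derived length when $n=4$. In 1963 V.~A.~Kreknin \cite{Kr} proved, for all $n$, that a Lie ring with a fixed-point-free automorphism of order $n$ is solvable of derived length bounded in terms of $n$. The corresponding statement for groups has been open since then. It is discussed in \cite{Kh1,Kh2}, and it is still recorded as open in the recent paper \cite{BM}.

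\begin{Conjecture*}
The derived length of a finite group with a fixed-point-free automorphism of order $n$ is bounded by a function of $n$.
\end{Conjecture*}

The conjecture reduces to $p$-groups. The obstacle is that the derived length of a $p$-group can exceed that of its associated Lie ring. Kreknin's theorem does transfer to $p$-groups of class less than $p$, through the Lazard correspondence, and A.~Shalev \cite{Sh} obtained a bound that depends on the rank of $G$ as well as on $n$. We know of no earlier bound in terms of $n$ alone for a composite $n>4$.

We prove the conjecture for every $n$ away from a finite set of primes, and we prove it in full in the first open case.

\begin{TheoremA}
For every natural number $n$ there are a number $f(n)$ and a finite set of primes $\pi(n)$, containing no prime congruent to $1$ modulo $n$, with the following property. If $G$ is a finite group with a fixed-point-free automorphism of order $n$, and no prime in $\pi(n)$ divides $|G|$, then $\dl(G)\le f(n)$.
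\end{TheoremA}

\begin{TheoremB}
There is a constant $C$ such that every finite group with a fixed-point-free automorphism of order $6$ has derived length at most $C$.
\end{TheoremB}

For $p$-groups our bounds depend only on the number $d$ of distinct eigenvalues of $\varphi$, and not on its order. We obtain $\dl(G)\le d(2^d+1)$ if $p$ is large in terms of $d$ (Theorem \ref{large}), and $\dl(G)\le 2^d-1$ if the eigenvalues lie in $\F_p$ (Theorem \ref{split}).

The proofs bear some resemblance to the work of A.~Jaikin-Zapirain and J.~Tent \cite{JT} on real classes of $2$-groups. They turn their hypothesis into the absence of the eigenvalue $-1$ in the action on certain abelian sections \cite[Lemma 4.4 and Proposition 4.5]{JT}. They then pass by the logarithm to a Lie algebra, where Kneser's classification applies. Here the missing eigenvalue is $1$, and Kreknin's theorem takes the place of Kneser's. There is one essential difference. The hypothesis in \cite{JT} bounds the rank, so an infinite family of groups has a $p$-adic analytic limit with a Lie algebra. In our problem the rank is unbounded, and we must pass to Lie rings one subgroup at a time.

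For large $p$, we show that the eigenvalues of largest multiplicative order give rise to a normal set of elements which are unipotent of bounded degree on every abelian normal section. Any bounded number of these elements act as a group of class less than $p$, and this group has a logarithm. When the eigenvalues lie in $\F_p$, we find subgroups which play the role of the subrings in Kreknin's induction. For $n=6$, we use a normal subgroup which is a product of invariant normal subgroups of bounded class, together with an analogue of Fitting's theorem for the derived length.

We do not prove the whole conjecture. For composite $n>6$ the primes in $\pi(n)$ are left open. The set $\pi(n)$ can be computed from the proof, but it is very large.

\section{Finite $p$-group preliminaries}

Let $G$ be a finite $p$-group and $\varphi$ an automorphism of $G$. The word {\bf invariant} will always mean $\varphi$-invariant, and a section $A/B$ is invariant if $A$ and $B$ are. An {\bf eigenvalue} of $\varphi$ is an element of $\overline{\F}_p$ which is an eigenvalue of $\varphi$ on some invariant elementary abelian section. By the Jordan--H\"older theorem, all eigenvalues already occur on the factors of any one invariant subnormal series with elementary abelian factors.

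\begin{Lemma}\label{eigen}
The automorphism $\varphi$ is fixed-point-free if and only if $1$ is not an eigenvalue of $\varphi$. Moreover, $\varphi$ and its $p'$-part have the same eigenvalues.
\end{Lemma}

\begin{proof}
An automorphism $\varphi$ of a finite group is fixed-point-free if and only if the map $x\mapsto x^{-1}x^\varphi$ is onto. Hence this property passes to invariant sections. Conversely, a non-trivial fixed element has non-trivial image in some factor of a characteristic series with elementary abelian factors. On each of these factors the $p'$-part of $\varphi$ acts as the semisimple part of $\varphi$.
\end{proof}

Thus we may assume that $\varphi^n=1$, where $p\nmid n$, and we do so for the rest of this section. Let $R=\Z_p[\omega]$, where $\omega$ is a primitive $n$th root of unity. If $\varphi$ acts on a finite abelian $p$-group $V$, then
$$V\otimes_{\Z_p}R=\bigoplus_{a\in\Z/n}V_a,$$
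where $\varphi$ acts on $V_a$ as multiplication by $\omega^a$. The elements of $V_a$ are {\bf homogeneous of weight} $a$. Let $m_a(G)$ be the sum of the lengths of the $R$-modules $V_a$, where $V$ runs over the factors of an invariant subnormal series of $G$ with abelian factors. This number does not depend on the series. The set of {\bf weights} of $G$ is
$$\wt(G)=\{a\in\Z/n:\ m_a(G)\neq0\}.$$
The weights correspond bijectively to the eigenvalues, and $\varphi$ is fixed-point-free exactly when $0\notin\wt(G)$. The {\bf order} of a weight is its order in $\Z/n$.

By Nakayama's lemma, $G/G'$ and $G/\Phi(G)$ have the same weights. The weights of an irreducible $\F_p\langle\varphi\rangle$-module are $a,pa,p^2a,\dots$ for some $a$. They have the same order, and each has multiplicity one.

We call an invariant subgroup $X$ an {\bf $s$-block} if $X/\Phi(X)$ is an irreducible $\F_p\langle\varphi\rangle$-module whose weights have order $s$.

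\begin{Lemma}\label{blocks}
The following holds.
\begin{enumerate}
\item If $X$ is an $s$-block, then the $R$-module $(X/X')\otimes R$ is generated by homogeneous elements with pairwise distinct weights, all of order $s$.
\item If $N$ is the normal closure in $G$ of the $s$-blocks, then $N$ is invariant and $G/N$ has no weight of order $s$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) follows from Nakayama's lemma. Clearly $N$ is invariant. Suppose that $A/B$ is an irreducible invariant elementary abelian section with $N\le B$ and with weights of order $s$. Choose an invariant subgroup $X$ minimal subject to $XB=A$. Then $\Phi(X)\le X\cap B$, and by Maschke's theorem $(X\cap B)/\Phi(X)$ has an invariant complement in $X/\Phi(X)$. Minimality gives $X\cap B=\Phi(X)$. So $X$ is an $s$-block, and $X\le N\le B$, a contradiction.
\end{proof}

Let $\delta_k$ be the $k$th derived word, in $2^k$ variables.

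\begin{Lemma}\label{normalset}
Let $N$ be generated by a subset $Y$ which is closed under conjugation in $N$. Then $N^{(k)}$ is generated by the elements $\delta_k(y_1,\dots,y_{2^k})$ with $y_i\in Y$.
\end{Lemma}

\begin{proof}
The set of commutators $[y_1,y_2]$ is closed under conjugation. So it generates a normal subgroup, and this subgroup is $N'$. Now use induction on $k$.
\end{proof}

A {\bf filtration} of $G$ is a chain of invariant subgroups $G=G_1\ge G_2\ge\cdots$ which reaches $1$ and satisfies $[G_i,G_j]\le G_{i+j}$. Commutation makes $L=\bigoplus_i G_i/G_{i+1}$ a Lie ring. The algebra $L\otimes R$ is $\Z/n$-graded by weights, and its non-zero components are indexed by $\wt(G)$. We write $L(G)$ for the Lie ring of the lower central series. It is generated by $G/G'$.

Lie rings act on the right. If $V$ is an $L$-module and $S\subseteq L$, then $VS^c$ denotes the span of the elements $vx_1\cdots x_c$ with $v\in V$ and $x_i\in S$.

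Let $W$ be an invariant abelian section of $G$ normalized by an invariant subgroup $M$. Let $\Delta$ be the augmentation ideal of $\Z M$, and put
$$\gr_MW=\bigoplus_{j\ge0}W\Delta^j/W\Delta^{j+1}.$$
Since $\gamma_i(M)-1\subseteq\Delta^i$, this is an $L(M)$-module on which $g\gamma_{i+1}(M)$ acts as $g-1$. The action is compatible with $\varphi$, and so with the weights.

\begin{Lemma}\label{graded}
If $(\gr_MW)L(M)^c=0$, then $W\Delta^c=0$. In this case $W(g-1)^c=0$ for every $g\in M$, and $\gamma_c(M)$ centralizes $W$.
\end{Lemma}

\begin{proof}
The hypothesis gives $W\Delta^c=W\Delta^{c+1}$, and $\Delta$ acts nilpotently on $W$.
\end{proof}

\section{Lie ring preliminaries}

We need both Kreknin's theorem and the main step of its proof. The form of the theorem that counts the non-zero components is due to Shalev \cite{Sh}. When we compare weights by size, we identify $\Z/n$ with $\{0,1,\dots,n-1\}$.

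\begin{Lemma}\label{step}
Let $L$ be a $\Z/n$-graded Lie ring with $L_0=0$ which is generated by the components $L_a$ with $a\ge j$. Then $[L,L]\cap L_j$ lies in the subring generated by the components $L_a$ with $a>j$.
\end{Lemma}

\begin{proof}
The group $[L,L]\cap L_j$ is spanned by brackets $[u,x]$ with $x\in L_a$, $a\ge j$, $u\in L_b$ and $a+b\equiv j\pmod n$. If $u\ne0$, then $b\neq0$. Hence $a>j$ and $b=n+j-a>j$.
\end{proof}

\begin{Lemma}\label{kreknin}
A $\Z/n$-graded Lie ring $L$ with $L_0=0$ and at most $d$ non-zero components has derived length at most $2^d-1$.
\end{Lemma}

\begin{proof}
We may assume that the non-zero components have weights $a_1<\dots<a_d$. For a graded subring $M$, let $M[j]$ be the subring generated by the $M_{a_i}$ with $i>j$. We show by induction on $j$ that $M^{(2^j-1)}\subseteq M[j]$ for all $M$. This is clear for $j=0$.

Let $j\geq1$ and $K=M[j-1]$. Lemma \ref{step} gives $K'[j-1]\subseteq M[j]$. Applying the inductive hypothesis to $M$ and to $K'$, we get
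$$M^{(2^j-1)}\subseteq (K')^{(2^{j-1}-1)}\subseteq K'[j-1]\subseteq M[j].$$
Finally, $L[d]=0$.
\end{proof}

\begin{Corollary}\label{lazard}
Let $G$ be a finite $p$-group with a fixed-point-free automorphism that has at most $d$ eigenvalues. Then the Lie ring of any filtration of $G$ has derived length at most $2^d-1$. If $G$ has class less than $p$, then $\dl(G)\le2^d-1$.
\end{Corollary}

\begin{proof}
The first statement follows from Lemmas \ref{eigen} and \ref{kreknin}. If the class is less than $p$, the Lazard correspondence (\cite{La}, \cite[Chapter 10]{Kh2}) defines on the set $G$ a Lie ring which admits the same automorphisms as $G$. This Lie ring has the same derived series and the same lower central factors as $G$. Hence it has the same weights, and Lemma \ref{kreknin} applies to it.
\end{proof}

The next lemma is a quantitative version of a known property of Engel elements in solvable Lie algebras of characteristic zero (compare \cite{Ha}). The identity used in the first half of its proof is the one behind the Kleinecke--Shirokov theorem.

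\begin{Lemma}\label{nil}
For $k\ge0$ and $r,m\ge1$ there is a number $c(k,r,m)$ with the following property. Let $p>2^km$ be a prime and $R$ a commutative $\Z_p$-algebra. Let $L$ be a Lie $R$-algebra of derived length at most $k$ generated by $x_1,\dots,x_r$. If $V$ is an $L$-module with $Vx_i^m=0$ for all $i$, then $VL^{c(k,r,m)}=0$.
\end{Lemma}

\begin{proof}
We may always replace $L$ by its image in $\End_R(V)$.

Suppose first that $L$ is nilpotent of class at most $e$ and that $p>m$. We show by induction on $e$ that
\begin{equation}\label{nilbound}
VL^{b(e)}=0,\qquad\text{where } b(e)=\prod_{j=1}^e mr^j .
\end{equation}
The case $e=0$ is trivial. For $e\ge1$, the central ideal $Z=\gamma_e(L)$ is spanned by the $r^e$ left-normed commutators $z$ of length $e$ in the generators. We claim that each of them satisfies $z^m=0$. For $e=1$ this is the hypothesis. For $e>1$ write $z=[x_i,y]$ with $y\in L$. The derivation $D=[\,\cdot\,,y]$ of $\End_R(V)$ satisfies $D(x_i)=z$ and $D(z)=0$. Therefore
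$$0=D^m(x_i^m)=m!\,z^m,$$
which proves the claim. It follows that $VZ^{mr^e}=0$. Each factor $VZ^i/VZ^{i+1}$ is a module for $L/Z$, so (\ref{nilbound}) follows by induction.

We prove the lemma by induction on $k$, the case $k=0$ being trivial. As $x_i^m=0$ in $\End_R(V)$, we have $(\ad x_i)^{2m}=0$ on $L$. For $1\le j\le k-1$, the factor $L^{(j)}/L^{(j+1)}$ is a module for $L/L^{(j)}$, which has derived length at most $k-1$. Since $p>2^{k-1}\cdot 2m$, the inductive hypothesis applies to this module. Thus $L$ is nilpotent of class at most $1+(k-1)c(k-1,r,2m)$, and (\ref{nilbound}) completes the proof.
\end{proof}

\section{Large primes}

In this section we carry out the main step in the proof of Theorem A. We start with an observation on cyclic groups.

\begin{Lemma}\label{coset}
Let $\Gamma$ be a subgroup of order $s$ of $\Z/n$ and let $b\notin\Gamma$. Then $b+\Gamma$ contains an element of order greater than $s$.
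\end{Lemma}

\begin{proof}
The coset is the product of its primary components $b_q+\Gamma_q$. If $b_q\in\Gamma_q$, then this component contains a generator of $\Gamma_q$. Otherwise $b_q$ has order greater than $|\Gamma_q|$, because the subgroups of a cyclic $q$-group form a chain. The second case occurs for at least one prime $q$.
\end{proof}

\begin{Theorem}\label{large}
For every $d\ge1$ there is a number $p_0(d)$ with the following property. Let $p>p_0(d)$ be a prime, and let $G$ be a finite $p$-group with a fixed-point-free automorphism $\varphi$ that has at most $d$ eigenvalues. Then $\dl(G)\le d(2^d+1)$.
\end{Theorem}

\begin{proof}
Put
$$k=2^d-1,\qquad c_1=c(k,d,d),\qquad c_2=c(k,2^kd,c_1),$$
and let $p_0(d)=\max\{2^kd,\,2^kc_1,\,c_2\}$. By Lemma \ref{eigen} we may assume that $\varphi$ has order $n$ prime to $p$. We may also assume that $G\neq1$.

Let $s$ be the largest order of a weight of $G$. Let $Y$ be the union of all $G$-conjugates of all $s$-blocks, and let $N=\langle Y\rangle$. The set $Y$ is normal and invariant. By Lemma \ref{blocks}(2), $G/N$ has no weight of order $s$. The weights of $G$ have at most $d$ different orders. Hence, by induction on the number of these orders, it suffices to prove that $\dl(N)\le k+2$.

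In the first two claims, $W=A/B$ is an abelian section in which $A$ and $B$ are invariant normal subgroups of $G$.

\begin{Claim}\label{unipotent}
$W(y-1)^{c_1}=0$ for every $y\in Y$.
\end{Claim}

\begin{proof}
Since $W$ is a $G$-module, the statement is preserved by conjugation. So we may assume that $y$ lies in an $s$-block $X$. By Lemma \ref{blocks}(1), the algebra $L(X)\otimes R$ is generated by at most $d$ homogeneous elements whose weights have order $s$. Let $x$ be one of them, of weight $a$.

Suppose that $vx^d\neq0$ for some $v\in(\gr_XW)\otimes R$ of weight $b$. Then $b,b+a,\dots,b+da$ all belong to $\wt(G)$. Two of them must coincide, so $\wt(G)$ contains the whole coset $b+\langle a\rangle$. This coset does not contain $0$. By Lemma \ref{coset} it contains an element of order greater than $s$, against the choice of $s$.

Thus $x^d$ acts as zero. By Corollary \ref{lazard}, $L(X)$ has derived length at most $k$. The claim now follows from Lemmas \ref{nil} and \ref{graded}.
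\end{proof}

\begin{Claim}\label{centralizes}
$N^{(k)}$ centralizes $W$.
\end{Claim}

\begin{proof}
By Lemma \ref{normalset}, it is enough to show that $\delta_k(y_1,\dots,y_{2^k})$ centralizes $W$ for all $y_1,\dots,y_{2^k}\in Y$. Let $M$ be the smallest invariant subgroup that contains the $y_i$. The action of $\varphi$ on $M/\Phi(M)$ is semisimple with at most $d$ eigenvalues, so its minimal polynomial has degree at most $d$. Hence $M$ is generated by the $2^kd$ elements $y_i^{\varphi^j}$ with $0\le j<d$, and these belong to $Y$.

Their images in $M/M'$ generate $L(M)$. By Claim \ref{unipotent}, the $c_1$th power of each image acts as zero on $\gr_MW$. Also, $L(M)$ has derived length at most $k$. By Lemmas \ref{nil} and \ref{graded}, $\gamma_{c_2}(M)$ centralizes $W$.

So $M/C_M(W)$ is an invariant section of $G$ of class less than $p$. By Corollary \ref{lazard} its derived length is at most $k$, as required.
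\end{proof}

Now let $D=N^{(k)}$ and apply Claim \ref{centralizes} to $W=\gamma_2(D)/\gamma_4(D)$. We obtain $\gamma_3(D)=\gamma_4(D)$. Hence $\gamma_3(D)=1$ and $\dl(N)\le k+2$.
\end{proof}

\section{Eigenvalues in the prime field}

Kreknin's induction runs through the subrings generated by the components of large weight. A group has no components to generate with. However, when the eigenvalues lie in $\F_p$, we can use instead a subgroup which is minimal among those that contain all composition factors of large weight.

\begin{Theorem}\label{split}
Let $G$ be a finite $p$-group with a fixed-point-free automorphism $\varphi$ that has exactly $d$ eigenvalues, all of them in $\F_p$. Then $\dl(G)\le2^d-1$.
\end{Theorem}

\setcounter{Claim}{0}
\begin{proof}
We may assume that $\varphi$ has order prime to $p$. Then $\varphi^{p-1}$ is trivial on $G/\Phi(G)$, and so on $G$. We take $n=p-1$, so that $R=\Z_p$ and every irreducible invariant section has order $p$.

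Let $a_1<\dots<a_d$ be the weights of $G$. If $H\le M$ are invariant subgroups, we say that $H$ is {\bf $j$-full} in $M$ when $m_{a_i}(H)=m_{a_i}(M)$ for all $i>j$.

\begin{Claim}\label{intersect}
If $H$ is $j$-full in $M$ and $K\le M$ is invariant, then $H\cap K$ is $j$-full in $K$.
\end{Claim}

\begin{proof}
Refining the series of successive normalizers of $H$, we get an invariant subnormal series from $H$ to $M$ with factors of order $p$. The weights of these factors lie in $\{a_1,\dots,a_j\}$. After intersecting with $K$, each factor either becomes trivial or keeps its weight.
\end{proof}

\begin{Claim}\label{full}
If $H$ is $j$-full in $M$, then $M^{(2^j-1)}\le H$.
\end{Claim}

\begin{proof}
We use induction on $j$, for all pairs $H\le M$. If $j=0$, then $H=M$.

Let $j\ge1$, and let $K$ be a minimal $(j-1)$-full subgroup of $M$. By induction,
\begin{equation}\label{first}
M^{(2^{j-1}-1)}\le K.
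\end{equation}
If $K/\Phi(K)$ had a weight smaller than $a_j$, then $K$ would have an invariant maximal subgroup with a quotient of this weight. That subgroup would again be $(j-1)$-full in $M$. Therefore $L=L(K)$ is generated by its components of weight at least $a_j$.

Consider the graded subring
$$\mathfrak h=\bigoplus_{i\ge1}(H\cap\gamma_i(K))\gamma_{i+1}(K)/\gamma_{i+1}(K)$$
of $L$. For all $a$ we have $m_a(\mathfrak h)=m_a(H\cap K)$ and $m_a(L)=m_a(K)$. By Claim \ref{intersect}, $\mathfrak h$ contains $L_a$ for every $a>a_j$. By Lemma \ref{step} it also contains $[L,L]\cap L_{a_j}$. So $\mathfrak h\cap[L,L]$ and $[L,L]$ have the same component in each weight $a\ge a_j$.

Now $[L,L]=\bigoplus_{i\ge2}\gamma_i(K)/\gamma_{i+1}(K)$. Hence
$$m_a([L,L])=m_a(K')\qquad\text{and}\qquad m_a(\mathfrak h\cap[L,L])=m_a(H\cap K').$$
Thus $H\cap K'$ is $(j-1)$-full in $K'$, and induction gives $(K')^{(2^{j-1}-1)}\le H$. Together with (\ref{first}), this proves the claim.
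\end{proof}

The trivial subgroup is $d$-full in $G$, so the theorem follows from Claim \ref{full}.
\end{proof}

\section{Automorphisms of order 6}

Our first result holds for all primes and all orders. It is an analogue of Fitting's theorem in which the number of normal subgroups plays no role.

\begin{Proposition}\label{fitting}
Let $G$ be a finite $p$-group with a fixed-point-free automorphism that has at most $d$ eigenvalues. If $G$ is generated by invariant normal subgroups $N_i$ of derived length at most $\ell$, then $\dl(G)\le\ell(2^d-1)$.
\end{Proposition}

\begin{proof}
The subgroup generated by the $N_i'$ satisfies the hypothesis with $\ell-1$ in place of $\ell$, and the quotient by it satisfies the hypothesis with $\ell=1$. So we may assume that all $N_i$ are abelian.

Let $k=2^d-1$ and $r=2^k$. By Lemma \ref{normalset}, it suffices to show that $w=\delta_k(y_1,\dots,y_r)$ is trivial whenever $y_j\in N_{i_j}$. The invariant subgroup $M=N_{i_1}\cdots N_{i_r}$ has class at most $r$, by Fitting's theorem. The image of $w$ in $\gamma_r(M)/\gamma_{r+1}(M)$ is a value of $\delta_k$ in $L(M)$, which is zero by Corollary \ref{lazard}. Hence $w\in\gamma_{r+1}(M)=1$.
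\end{proof}

We shall apply this to the normal closures of the $6$-blocks. In the next three statements, $R$ is a commutative ring in which $2$ is invertible, and $L$ is a $\Z/6$-graded Lie $R$-algebra with $L_0=0$. We fix $x\in L_1$ and denote by $I$ the ideal that it generates. All modules are graded.

\begin{Lemma}\label{twoclasses}
If $V$ is an $L$-module with $V_0=V_3=0$, then $VI^4=0$.
\end{Lemma}

\begin{proof}
We replace $L$ by its image in $\End_R(V)$. Put $P=L_1+L_4$ and $Q=L_2+L_5$. Then $P$ maps $V_1+V_4$ into $V_2+V_5$ and annihilates $V_2+V_5$, while $Q$ does the opposite. Hence $PP=QQ=0$. For the same reason, if $u\in P$ and $y\in Q$ commute, then $uy=yu=0$. This applies to the pairs $L_1,L_5$ and $L_4,L_2$.

Call a homogeneous element of weight $1$ or $2$ a {\bf letter of the first kind}, and one of weight $4$ or $5$ a {\bf letter of the second kind}. We have shown that a product of two letters of different kinds is zero. Thus in a non-zero word the weights alternate between $1$ and $2$, or between $4$ and $5$. Note that bracketing with $L_3$ changes the kind of a letter. We need two further facts.

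(i) {\it Let $l=[m,t]$, where $m$ is a letter and $t\in L_3$. Then $l'll''=0$ for all letters $l',l''$.}

We may assume that $l'$ and $l''$ are of the same kind as $l$. Then $l'm=ml''=0$. Bracketing the relation $l'm=0$ with $t$ gives $[l',t]m+l'l=0$. Multiplying on the right by $l''$ proves (i).

(ii) {\it A word of length at least $4$ in which $x$ occurs twice is zero.}

We may assume that the letters lie alternately in $L_1$ and $L_2$. For $u,u'\in L_1$ and $y\in L_2$ we have
$$uyu'+u'yu=[[u,y],u']\in L_4 .$$
This element is a letter of the second kind, and it is also a sum of words in letters of the first kind. So its product with any letter, on either side, is zero. Therefore, in a word of length at least $4$, interchanging two letters from $L_1$ at distance $2$ only changes the sign. We may thus assume that our word contains $xyx=\frac12(xyx+xyx)$, and then it is zero. This proves (ii).

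Now let $S=Rx+[P+Q,L_3]$ and $J=S+[S,P+Q]$. Since $[P+Q,P+Q]\subseteq L_3$ and $[L_3,L_3]=0$, the submodule $J$ is an ideal, so $I\subseteq J$. Call a letter {\bf special} if it is $x$ or it is of the form described in (i). Every element of $J$ is a linear combination of words that contain a special letter. So a product of four elements of $J$ is a combination of words with at least four special letters. In such a word at least two special letters are not at the ends, and the word is zero by (i) or (ii).
\end{proof}

The argument with subset sums in the following proof goes back to Higman \cite{Hi}.

\begin{Lemma}\label{classe}
If $V$ is an $L$-module with $V_0=0$ which is annihilated by $\gamma_{e+1}(I)$, then $VI^{11^e}=0$.
\end{Lemma}

\begin{proof}
We use induction on $e$, the case $e=0$ being trivial. Let $e\geq 1$, replace $L$ by its image in $\End_R(V)$, and put $Z=\gamma_e(I)$. This is an abelian graded ideal of $L$. The factors $VZ^i/VZ^{i+1}$ are $L$-modules annihilated by $\gamma_e(I)$. Hence it is enough to prove that $VZ^{11}=0$.

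The elements of $Z$ commute and $V_0=0$. So a product of homogeneous elements of $Z$ is zero whenever the subset sums of their weights cover $\Z/6$. This happens if the product contains any of the following:
\begin{enumerate}
\item[(a)] a factor of weight $3$ and two factors of weights other than $3$;
\item[(b)] a factor of odd weight and two factors of even weight;
\item[(c)] five factors of weights $\pm1$.
\end{enumerate}
Consequently, in a non-zero product of six homogeneous elements of $Z$, either some factor has weight $3$ or all factors lie in $E=Z_2+Z_4$. Thus
\begin{equation}\label{sum}
VZ^6\subseteq VZ_3+U,\qquad\text{where } U=VE^6\subseteq VZ^6.
\end{equation}

We claim that $U$ is a submodule annihilated by $I$. It is clearly preserved by the elements of $L$ of even weight. Vectors of even weight are annihilated by $E^2$, so $U$ is spanned by elements $ve_1\cdots e_6$ with $v$ of odd weight and $e_i\in E$. If $y\in L$ has odd weight, then
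$$ve_1\cdots e_6y=(vy)e_1\cdots e_6+\sum_{i=1}^6 ve_1\cdots[e_i,y]\cdots e_6 .$$
The first term vanishes because $vy$ has even weight, and the others vanish by (b). So $U$ is a submodule. Its annihilator is an ideal containing $x$, which proves the claim.

Since $V_0=0$, the component of weight $3$ of $VZ_3$ is zero. By (\ref{sum}), the module $VZ^6/U$ has zero components in weights $0$ and $3$. Lemma \ref{twoclasses} gives $VZ^{10}\subseteq U$, and so $VZ^{11}=0$.
\end{proof}

\begin{Corollary}\label{ideal}
There is an absolute constant $c$ such that the ideal of $L$ generated by one element of $L_1$ and one element of $L_5$ has $c$th lower central term equal to zero.
\end{Corollary}

\begin{proof}
We have $\gamma_2(I)\subseteq L'$. If $\gamma_{e+1}(I)\subseteq L^{(j)}$, then Lemma \ref{classe} applied to $L^{(j)}/L^{(j+1)}$ gives $\gamma_{e+1+11^e}(I)\subseteq L^{(j+1)}$. Since $L^{(31)}=0$ by Lemma \ref{kreknin}, the class of $I$ is bounded by an absolute constant. Reversing the signs of the weights, we get the same bound for an element of $L_5$. Finally, the class of a sum of two nilpotent ideals is at most the sum of their classes.
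\end{proof}

Unlike the derived length, this information passes from the Lie ring to the group, provided that the filtration is well chosen.

\begin{Proposition}\label{closure}
Let $p\ge5$, and let $G$ be a finite $p$-group with a fixed-point-free automorphism $\varphi$ such that $\varphi^6=1$. If $X$ is a $6$-block of $G$, then $\gamma_c(X^G)=1$, where $c$ is the constant of Corollary \ref{ideal}.
\end{Proposition}

\begin{proof}
Fix an integer $t$ greater than the class of $G$. We consider formal commutators, with any bracketing, in which each entry is either an element of $G$ given degree $1$ or an element of $X$ given degree $t$. The degree of a formal commutator is the sum of the degrees of its entries.

Let $G_i$ be the subgroup generated by the values of the formal commutators of degree at least $i$. These subgroups are normal and invariant, and they form a filtration of $G$. Let $L$ be its Lie ring, and let $\bar X=XG_{t+1}/G_{t+1}\subseteq L$. The group $\bar X$ is a quotient of $X/X'$. By Lemma \ref{blocks}(1), $\bar X\otimes R$ is generated by an element of weight $1$ and an element of weight $5$, one of which may be zero. By Corollary \ref{ideal}, every Lie monomial in $L$ with at least $c$ entries from $\bar X$ is zero.

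Consider a formal commutator of degree $i\ge ct$ with non-trivial value. It has fewer than $t$ entries, by the choice of $t$. Hence at least $c$ of its entries have degree $t$. Its image in $G_i/G_{i+1}$ is a Lie monomial with at least $c$ entries from $\bar X$, so this image is zero. Therefore $G_i=G_{i+1}$ for all $i\ge ct$, that is, $G_{ct}=1$. Since $X^G\le G_t$, we conclude that $\gamma_c(X^G)\le G_{ct}=1$.
\end{proof}

\begin{Theorem}\label{six}
Let $G$ be a finite $p$-group with a fixed-point-free automorphism $\varphi$ such that $\varphi^6=1$. Then $\dl(G)\le31c+2$.
\end{Theorem}

\begin{proof}
We first note that a $\Z/6$-graded Lie ring $L=L_2\oplus L_3\oplus L_4$ has class at most $2$. Indeed, $L_3$ is central, $[L_2,L_4]=0$, and $[L_a,L_a,L_a]=0$ for $a=2,4$.

If $p=2$ or $p=3$, then the $p'$-part of $\varphi$ is fixed-point-free and has order dividing $3$ or $2$. Regarding $\Z/3$ and $\Z/2$ as subgroups of $\Z/6$, we see that $L(G)$ has class at most $2$. Hence so does $G$.

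Let $p\ge5$, and let $N$ be the normal closure of the $6$-blocks of $G$. By Lemma \ref{blocks}(2), $\wt(G/N)\subseteq\{2,3,4\}$, so $G/N$ has class at most $2$. The group $N$ is generated by the invariant normal subgroups $X^G$, where $X$ is a $6$-block. These have derived length at most $c$ by Proposition \ref{closure}. Proposition \ref{fitting}, with $d=5$, gives $\dl(N)\le31c$.
\end{proof}

\section{Proofs of Theorems A and B}

Let $G$ be a finite group with a fixed-point-free automorphism $\varphi$ of order $n\ge2$. By a theorem of P.~Rowley \cite{Ro}, which relies on the classification of finite simple groups, $G$ is solvable. The subgroup $\langle\varphi\rangle$ is nilpotent and self-normalizing in $G\rtimes\langle\varphi\rangle$, so it is a Carter subgroup. E.~C.~Dade \cite{Da} proved that the Fitting height of a finite solvable group is bounded in terms of the composition length of a Carter subgroup. Hence the Fitting height of $G$ is at most some number $h(n)$.

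Let $P$ be a Sylow $p$-subgroup of a factor of the Fitting series of $G$. Then $\varphi$ induces on $P$ a fixed-point-free automorphism whose eigenvalues are $n$th roots of unity other than $1$. In particular there are at most $n-1$ of them. Moreover,
\begin{equation}\label{reduction}
\dl(G)\le h(n)\max_P\dl(P).
\end{equation}

\begin{proof}[Proof of Theorem A]
The case $n=1$ is trivial. For $n\geq2$, let $\pi(n)$ be the set of primes $p\le p_0(n-1)$ with $p\not\equiv1\pmod n$. If $p>p_0(n-1)$, then $\dl(P)\le(n-1)(2^{n-1}+1)$ by Theorem \ref{large}. If $p\equiv1\pmod n$, then the eigenvalues lie in $\F_p$, and $\dl(P)\le2^{n-1}-1$ by Theorem \ref{split}. By (\ref{reduction}) we can take $f(n)=h(n)(n-1)(2^{n-1}+1)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem \ref{six} and (\ref{reduction}), we can take $C=h(6)(31c+2)$.
\end{proof}

\section{Further comments}

The argument of the last section gives slightly more than Theorem A. For an arbitrary finite group $G$ with a fixed-point-free automorphism of order $n$, it bounds $\dl(G)$ in terms of $n$ and the derived lengths of the Sylow $p$-subgroups with $p\in\pi(n)$. Also, Theorems \ref{large}, \ref{split} and \ref{six} extend at once to inverse limits of the groups that they describe. Hence these pro-$p$ groups are solvable, with no assumption on their rank or number of generators.

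Two steps in the proof of Theorem \ref{large} break down for small primes. One is the Lazard correspondence. The other is Lemma \ref{nil}: in characteristic $p$ the Heisenberg algebra has an irreducible module of dimension $p$ on which both generators act nilpotently. Proposition \ref{fitting} is valid for all primes, and it reduces the remaining cases to bounding the derived length of the normal closure of a single block. We think that the following special case should be considered first.

\begin{Conjecture}
The derived length of a finite $p$-group of exponent $p^a$ with a fixed-point-free automorphism of order $n$ is bounded in terms of $p^a$ and $n$.
\end{Conjecture}

\end{document}
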